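\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,top=3cm,right=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\sub}{\subset}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dima}{dim_A}
\DeclareMathOperator{\dimh}{dim_H}

\begin{document}

\title{Hardy--Rellich inequalities, polynomials and Assouad dimensions}
\author{Claude}
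\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize geometrically the open subsets of $\R^n$ in which Rellich's inequality, or a Hardy inequality of any higher order, holds with respect to the distance to the complement. The criterion involves no capacities. The only obstruction is a polynomial whose derivatives vanish on a weak tangent of the complement outside sets of small Hausdorff dimension, while the Assouad dimension of the tangent is large compared with the degree. We treat all integer orders with all powers of the distance as weights, and all fractional orders. Unlike in the first order case, the answer depends on the algebraic geometry of the complement. For instance, a third order inequality can be equivalent to six given points not lying on a conic.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subsetneq\R^n$, $n\ge2$, be a non-empty open set, and write $d_\Omega(x)=\dist(x,\Omega^c)$. Given an integer $m\ge1$ and exponents $1\le p<\infty$ and $\beta\in\R$, we say that $\Omega$ \emph{admits an $(m,p,\beta)$-Hardy inequality} if
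\begin{equation}\label{eq:hardy}
\int_\Omega |u|^p\,d_\Omega^{\beta-mp}\,dx\le C\int_\Omega|\nabla^m u|^p\,d_\Omega^{\beta}\,dx
\qquad\text{for all }u\in C_0^\infty(\Omega).
\end{equation}
By the Calder\'on--Zygmund estimate, the case $m=2$, $p>1$, $\beta=0$ is equivalent to \emph{Rellich's inequality}
\begin{equation}\label{eq:rellich}
\int_\Omega |u|^p\,d_\Omega^{-2p}\,dx\le C\int_\Omega|\Delta u|^p\,dx
\qquad\text{for all }u\in C_0^\infty(\Omega).
\end{equation}

The first order inequality is governed by the size of the complement. Ancona \cite{An}, Lewis \cite{Le} and Wannebo \cite{W1} proved it for uniformly fat complements, and the study of thin complements goes back to Aikawa \cite{Ai}. Koskela and Zhong \cite{KZ} found that intermediate sizes are excluded; see \cite{L1} for the weighted case. Lehrb\"ack \cite{L2} expressed these results in terms of Assouad dimensions. For $\beta<p-1$ he showed that it suffices for $\Omega^c$ to have dimension uniformly below, or uniformly above, $n-p+\beta$, and that thick and thin parts can be combined. He also showed that his sufficient and necessary conditions do not meet. For $\beta\ge p-1$ the accessibility of the boundary matters as well \cite{KL,L1}. Characterizations by means of capacities can be found in \cite{M,LS}.

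Much less is known for $m\ge2$. Besides results for special classes such as convex domains \cite{O}, there are the sufficient conditions obtained by iterating first order inequalities, and those of Wannebo \cite{W1,W2}, which use uniform lower bounds for polynomial capacities. Wannebo stressed that these capacities see the shape of $\Omega^c$ and not only its size. For $n=p=2$, Avkhadiev \cite{Av1,Av2} gave criteria in terms of uniform perfectness. Recently, Chen, Frank, Xiao, Yang, Yuan and Zhang \cite{CF} used cut-offs of polynomials to show that higher order inequalities can fail even if $d_\Omega$ is replaced by a capacitary distance.

The purpose of this paper is to give a geometric condition which is both necessary and sufficient for \eqref{eq:hardy}, for all values of the parameters and with no assumption on $\Omega$. A \emph{weak tangent} of $\Omega^c$ is a non-empty closed set obtained as a local limit of translated and dilated copies of $\Omega^c$; see Section~\ref{sect:prelim}. All dilation factors are allowed, so $\Omega^c$ is one of its own weak tangents. The critical dimensions for \eqref{eq:hardy} are
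\begin{equation}\label{eq:alpha}
\alpha_j=\alpha+jp,\quad j=0,1,\dots,\qquad\text{where }\alpha=n+\beta-mp.
\end{equation}
We call a polynomial $P\ne0$ \emph{negligible on} a closed set $F$ if
\[
\dimh\{x\in F:\nabla^jP(x)\ne0\}\le\alpha_j\qquad\text{for }j=0,\dots,\deg P.
\]
Here $\dimh$ is the Hausdorff dimension and $\dimh\emptyset=-\infty$. Thus for $\alpha_j<0$ the requirement is that $\nabla^jP=0$ on $F$. The Assouad dimension is denoted by $\dima$.

\begin{thm}\label{thm:main}
Let $m\ge1$, $1\le p<\infty$ and $\beta<p-1$. Then $\Omega$ admits an $(m,p,\beta)$-Hardy inequality if and only if
\[
\dima F<n+\beta-(m-\deg P)p
\]
whenever $F$ is a weak tangent of $\Omega^c$ and $P\ne0$ is a polynomial of degree less than $m$ which is negligible on $F$.
\end{thm}

For $m=1$ only constants occur, and the condition is the dichotomy of \cite{KZ,L1,L2} imposed on all weak tangents. Our main interest is in $m\ge2$, where obstructions of a different kind appear. Taking $P$ to be constant or affine, we obtain the following description of the open sets with a Rellich inequality.

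\begin{coro}\label{coro:rellich}
Let $1<p<\infty$. Inequality \eqref{eq:rellich} fails if and only if $\Omega^c$ has a weak tangent $F$ such that either
\begin{itemize}
\item[(i)] $\dimh F\le n-2p\le\dima F$, or
\item[(ii)] $\dimh F\le n-p\le\dima F$, and $\dimh(F\setminus H)\le n-2p$ for some affine hyperplane $H$.
\end{itemize}
In particular, for $n=3$ and $p=2$ it fails exactly when some weak tangent $F$ lies in a plane and satisfies $\dimh F\le1\le\dima F$.
\end{coro}

The bound $\beta<p-1$ in Theorem~\ref{thm:main} is sharp. To cover the remaining weights we look at the tangents from the inside. A \emph{limit domain} of $\Omega$ is a component of $\R^n\setminus F$, where $F$ is a weak tangent of $\Omega^c$. A domain $G$ is an \emph{unbounded John domain} if there is $c>0$ such that from every point of $G$ there starts a curve $\gamma\colon[0,\infty)\to G$, parametrized by arc length, with $d_G(\gamma(t))\ge ct$ for all $t$.

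\begin{thm}\label{thm:all}
Let $m\ge1$, $1\le p<\infty$ and $\beta\in\R$. Then $\Omega$ admits an $(m,p,\beta)$-Hardy inequality if and only if the following holds. Whenever $G$ is a limit domain of $\Omega$ and $P\ne0$ is a polynomial of degree $k<m$ such that
\begin{equation}\label{eq:int}
\int_{G\cap B}|P|^p\,d_G^{\beta-mp+t}\,dx<\infty\qquad\text{for all balls $B$ and all }t>0,
\end{equation}
then $G$ is an unbounded John domain and $\dima\partial G<n+\beta-(m-k)p$.
\end{thm}

It follows that \eqref{eq:hardy} is an open-ended condition in $(p,\beta)$ for every $m$; see Corollary~\ref{coro:open}.

The method also applies to fractional orders. Let $\|\cdot\|_{\dot F^s_{p,q}}$ be the homogeneous Triebel--Lizorkin norm on $\R^n$. It is comparable to $\|(-\Delta)^{s/2}u\|_{p}$ for $q=2$ and to the Gagliardo seminorm of order $s$ for $q=p$. Earlier results for thick and thin sets are in \cite{DV,IV1,IV2}.

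\begin{thm}\label{thm:frac}
Let $s\in(0,\infty)\setminus\N$, $1<p<\infty$ and $1\le q\le\infty$, and take $\alpha=n-sp$ in \eqref{eq:alpha}. The inequality
\begin{equation}\label{eq:frac}
\int_\Omega|u|^p\,d_\Omega^{-sp}\,dx\le C\|u\|_{\dot F^s_{p,q}}^p\qquad\text{for all }u\in C_0^\infty(\Omega)
\end{equation}
holds if and only if $\dima F<n-(s-\deg P)p$ whenever $F$ is a weak tangent of $\Omega^c$ and $P\ne0$ is a polynomial of degree less than $s$ which is negligible on $F$. In particular, its validity does not depend on $q$.
\end{thm}

The polynomials cannot be eliminated from these statements. Indeed, the next corollary shows that deciding \eqref{eq:hardy} includes the classical problem of whether there is a hypersurface of given degree with given multiple points.

\begin{coro}\label{coro:alg}
Let $1\le b<n$ be an integer, let $S\sub\R^b$ be finite and non-empty, and assume that neither $n/p$ nor $b/p$ is an integer. Then $\R^n\setminus(S\times\Z^{n-b})$ admits an $(m,p,0)$-Hardy inequality if and only if there is no polynomial $P\ne0$ on $\R^b$ with
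\[
\deg P\le m-b/p\qquad\text{and}\qquad \nabla^jP=0\text{ on $S$ for all }0\le j<m-n/p.
\]
\end{coro}

For example, if $S\sub\R^2$ and $2<p<5/2$, then $\R^5\setminus(S\times\Z^3)$ admits a $(3,p,0)$-Hardy inequality exactly when $S$ does not lie on a conic. We shall also see that Rellich's inequality in $\R^3$ is not bi-Lipschitz invariant. Hence no condition formulated only through dimensions, Hausdorff contents or first order Hardy inequalities can characterize it.

Let us describe the proofs. For sufficiency, we start from functions violating the inequality and rescale them around one Whitney cube. The cube is chosen so that the mass of the function is controlled, up to logarithmic factors, at all smaller and all larger scales at once. The choice is an averaging argument in the spirit of the mass transport principle and of local limits of graphs \cite{BLPS,BS}. The rescaled functions converge to a polynomial $P$. The small scales then show that $P$ is negligible, and the large scales bound the Assouad dimension from below. As this is a compactness argument, it gives no value for the constant in \eqref{eq:hardy}.

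For necessity, we test the inequality with cut-offs of a polynomial, as in the theory of polynomial capacities \cite{M,MM}. This gives an isoperimetric inequality on a weighted graph of cubes. On the graph one can truncate and take powers, which is not possible in higher order Sobolev spaces, and so the self-improvement and covering scheme of \cite{KZ,L2} becomes available. The relation between numbers of Whitney cubes and dimensions, used in both directions, has been studied in \cite{KLV}.

Section~\ref{sect:prelim} contains the definitions and some elementary lemmas. The rescaling is carried out in Section~\ref{sect:blow}. The sufficiency and necessity parts of Theorems~\ref{thm:main} and~\ref{thm:all} are proved in Sections~\ref{sect:suff} and~\ref{sect:nec}, and Theorem~\ref{thm:frac} in Section~\ref{sect:frac}. In Section~\ref{sect:ex} we prove Corollary~\ref{coro:alg} and give examples.

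The letters $C$ and $c$ stand for positive constants that may change from line to line, and $a\simeq a'$ means that $ca\le a'\le Ca$.

\section{Tangents, polynomials and systems of cubes}\label{sect:prelim}

Balls are open. Cubes are closed and have sides parallel to the axes, and a cube $Q$ has center $x_Q$ and side length $\ell(Q)$. Concentric dilates are written $\lambda B$ and $\lambda Q$, and $F_\rho=\{x:\dist(x,F)<\rho\}$. The \emph{Assouad dimension} $\dima F$ is the infimum of the $a\ge0$ for which there is $C$ such that $F\cap B(z,r)$ can be covered by $C(r/\rho)^a$ balls of radius $\rho$ whenever $z\in F$ and $0<\rho<r<\infty$. Large radii are included, so that $\dima\Z^n=n$. See \cite{Fr} for background.

A non-empty closed set $F$ is a \emph{weak tangent} of a closed set $E$ if there are maps $T_i(x)=(x-x_i)/r_i$, with $x_i\in\R^n$ and $r_i>0$, such that $\dist(\cdot,T_iE)\to\dist(\cdot,F)$ locally uniformly. By the Arzel\`a--Ascoli theorem, any sequence $T_i$ for which $\dist(0,T_iE)$ is bounded has a subsequence producing a weak tangent.

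\begin{lemma}\label{lemma:inherit}
Let $F\neq\R^n$ be a weak tangent of $\Omega^c$. If \eqref{eq:hardy} holds in $\Omega$, then it holds with the same constant in $F^c$ and in each component of $F^c$. If \eqref{eq:frac} holds in $\Omega$, then it holds in $F^c$.
\end{lemma}

\begin{proof}
By scaling, the inequality holds uniformly in the sets $T_i\Omega$. A function $u\in C_0^\infty(F^c)$ belongs to $C_0^\infty(T_i\Omega)$ for large $i$, and $d_{T_i\Omega}\to d_{F^c}$ uniformly on its support. Finally, $d_G=d_{F^c}$ on each component $G$ of $F^c$.
\end{proof}

Write $\|P\|_A=\sup_A|P|$. Let $P$ be a polynomial of degree $k$, and let $A\sub A'$ be balls or cubes. The equivalence of norms in finite dimensions and Taylor's formula give
\begin{equation}\label{eq:poly}
\begin{gathered}
\int_A|P|^p\,dx\simeq|A|\,\|P\|_A^p,\qquad
\|\nabla^jP\|_A\le C\diam(A)^{-j}\|P\|_A,\\
\|P\|_{A'}\le C\Bigl(\frac{\diam A'}{\diam A}\Bigr)^k\|P\|_A,
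\end{gathered}
\end{equation}
with constants depending only on $n$, $k$ and $p$. To $P\neq0$ we associate the weight
\begin{equation}\label{eq:w}
w(Q)=\ell(Q)^\alpha\|P\|_Q^p\simeq\ell(Q)^{\alpha-n}\int_Q|P|^p\,dx,
\end{equation}
and we put $w(S)=\sum_{Q\in S}w(Q)$ for a family $S$ of cubes. Since $\nabla^kP$ is a non-zero constant, there is $c_P>0$ such that
\begin{equation}\label{eq:wlow}
w(Q)\ge c_P\,\ell(Q)^{\alpha_k}\qquad\text{for all cubes }Q.
\end{equation}

\begin{lemma}\label{lemma:negl}
Let $F$ be closed and let $P\ne0$ be a polynomial. Assume that for every ball $B$ and every sufficiently small $t>0$ there is $C$ such that
\begin{equation}\label{eq:nbhd}
\int_{B\cap F_\rho}|P|^p\,dx\le C\rho^{n-\alpha-t}\qquad\text{for }0<\rho<1.
\end{equation}
Then $P$ is negligible on $F$.
\end{lemma}

\begin{proof}
Fix $j$, a ball $B$ and $\tau>0$, and let $Z=\{z\in F\cap B:|\nabla^jP(z)|\ge\tau\}$. By \eqref{eq:poly}, $\int_{B(z,\rho)}|P|^p\ge c\tau^p\rho^{n+jp}$ for $z\in Z$. Thus a disjoint family of balls of radius $\rho<1$ centered in $Z$ has at most $C\rho^{-\alpha_j-t}$ members. As $t$ is arbitrarily small, $Z$ is empty if $\alpha_j<0$, and $\dimh Z\le\alpha_j$ otherwise. Countably many such sets cover $F\cap\{\nabla^jP\ne0\}$.
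\end{proof}

A \emph{system} is a family $\cC$ of cubes with side lengths in $2^{\Z}$ in which cubes of equal size have disjoint interiors. Cubes $Q,Q'\in\cC$ are \emph{neighbors}, written $Q\sim Q'$, if they intersect and $1/4\le\ell(Q)/\ell(Q')\le4$; in particular $Q\sim Q$. Each cube has at most $C(n)$ neighbors, and $w(Q)\simeq w(Q')$ for neighbors by \eqref{eq:poly}. We denote by $\kappa(Q,Q')\in[0,\infty]$ the distance in the resulting graph.

A \emph{Whitney decomposition} of an open set $U\ne\R^n$ is a system $\W$ of cubes with disjoint interiors and union $U$ such that
\[
\diam Q\le\dist(Q,U^c)\le4\diam Q\qquad\text{for all }Q\in\W.
\]
Intersecting cubes of $\W$ are neighbors. There is always a Whitney decomposition consisting of dyadic cubes \cite[Chapter VI]{St}. If $\W$ is a Whitney decomposition of $G$, then \eqref{eq:int} is equivalent to the case $\cC=\W$ of
\begin{equation}\label{eq:sum}
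\sum_{Q\in\cC,\ Q\sub B}\ell(Q)^t\,w(Q)<\infty\qquad\text{for all balls $B$ and all }t>0.
\end{equation}

\begin{lemma}\label{lemma:john}
Let $\W$ be a Whitney decomposition of a domain $G\neq\R^n$. Then $G$ is an unbounded John domain if and only if there is $N$ such that each $Q\in\W$ is within graph distance $N$ of a strictly larger cube. In this case there is $M\in\N$ such that for each $Q\in\W$ there are cubes $Q=R_0,R_1,R_2,\dots$ in $\W$ with
\begin{equation}\label{eq:chain}
2\le\ell(R_{i+1})/\ell(R_i)\le4,\qquad Q\sub MR_i,\qquad\kappa(Q,R_i)\le Mi.
\end{equation}
\end{lemma}

\begin{proof}
A John curve from $x_Q$ satisfies $d_G(\gamma(t))\ge\max\{ct,\ell(Q)-t\}\ge c'\ell(Q)$, and it enters a cube larger than $Q$ by time $C\ell(Q)$. The cubes met up to this time have sides comparable to $\ell(Q)$ and lie in $CQ$. Their number is therefore bounded, and this gives $N$.

Conversely, given $R_i$, let $R_{i+1}$ be a strictly larger cube at minimal graph distance from $R_i$. In a shortest chain from $R_i$ to $R_{i+1}$, all cubes but the last have sides between $4^{-N}\ell(R_i)$ and $\ell(R_i)$. Hence $\ell(R_{i+1})\le4\ell(R_i)$. Start from any $x\in Q$ and join the centers of consecutive cubes through common points. The part of this curve between $R_i$ and $R_{i+1}$ has distance at least $4^{-N}\ell(R_i)$ from $\partial G$, and the whole curve up to $R_{i+1}$ has length at most $C\ell(R_i)$. This proves the John property and \eqref{eq:chain}.
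\end{proof}

\section{Rescaling around a typical cube}\label{sect:blow}

Let $\W$ be a Whitney decomposition. For $Q\in\W$, $l\in\Z$ and $M\in\N=\{1,2,\dots\}$, define the finite families
\begin{align*}
\cA_{l,M}(Q)&=\{Q'\in\W:\ell(Q')=2^{-l}\ell(Q),\ Q'\sub MQ\},\\
\cB_{l,M}(Q)&=\{Q'\in\cA_{l,M}(Q):\kappa(Q,Q')\le M|l|\}.
\end{align*}
The point of the next lemma is that its bounds grow only polynomially in $l$.

\begin{lemma}\label{lemma:select}
There is $C_0=C_0(n)$ such that the following holds with $\Lambda_{l,M}=C_0(1+l^2)M^{n+2}$. Let $\W$ be a dyadic Whitney decomposition, and let $\nu,\sigma$ be measures on the countable set $\W$ with $\nu(\W)=1$ and $\sigma(\W)\le1$. Then there is $Q\in\W$ with $\nu(Q)>0$ such that, for all $l$ and $M$,
\begin{equation}\label{eq:down}
(\nu+\sigma)(\cA_{l,M}(Q))\le\Lambda_{l,M}\,\nu(Q),
\end{equation}
and
\begin{equation}\label{eq:up}
\nu(R)\le\Lambda_{l,M}\,(\#\cD)\,\nu(Q)
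\end{equation}
whenever $R\in\W$, $\cD\in\{\cA_{l,M}(R),\cB_{l,M}(R)\}$ and $Q\in\cD$.
\end{lemma}

\begin{proof}
Put
\[
\Theta_{l,M}(Q)=(\nu+\sigma)(\cA_{l,M}(Q))
+\sum_{R:\,Q\in\cA_{l,M}(R)}\frac{\nu(R)}{\#\cA_{l,M}(R)}
+\sum_{R:\,Q\in\cB_{l,M}(R)}\frac{\nu(R)}{\#\cB_{l,M}(R)}.
\]
A given cube belongs to $\cA_{l,M}(Q)$ for at most $(2M)^n$ cubes $Q$. Each of the last two terms has sum at most $1$ over $Q\in\W$. Thus $\sum_Q\Theta_{l,M}(Q)\le2(2M)^n+2$, and
\[
\Theta(Q)=\sum_{l\in\Z}\sum_{M\in\N}\frac{\Theta_{l,M}(Q)}{(1+l^2)M^{n+2}}
\qquad\text{satisfies}\qquad\sum_Q\Theta(Q)\le C_0=C_0\sum_Q\nu(Q).
\]
Hence some $Q$ with $\nu(Q)>0$ has $\Theta(Q)\le C_0\nu(Q)$. This cube has the required properties.
\end{proof}

In the rest of this section $\alpha\in\R$ and $1\le p<\infty$ are arbitrary, and $Q_0=[0,1]^n$. The functions $e_i$ below will be energy densities.

\begin{proposition}\label{prop:blow}
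Let $0\neq u_i\in C_0^\infty(\Omega)$, and let $e_i\ge0$ be measurable functions on $\R^n$ with
\[
\int_\Omega e_i\,dx\Big/\int_\Omega|u_i|^p\,d_\Omega^{\alpha-n}\,dx\longrightarrow0.
\]
After passing to a subsequence, there are maps $T_i(x)=(x-x_i)/r_i$ with $r_i\in2^\Z$ which produce a weak tangent $F$ of $\Omega^c$, a Whitney decomposition $\W_\infty\ni Q_0$ of $F^c$, and numbers $c_i>0$, such that
\[
v_i=c_i\,u_i\circ T_i^{-1},\qquad\tilde e_i=c_i^p\,r_i^{n-\alpha}\,e_i\circ T_i^{-1},\qquad\Omega_i=T_i\Omega
\]
have the following properties.
\begin{itemize}
\item[(a)] $\int_{Q_0}|v_i|^p=1$. For each $R\in\W_\infty$ the sequence $\int_R|v_i|^p$ is bounded and $\int_R\tilde e_i\to0$.
\item[(b)] $\sup_i\int_{B\cap\Omega_i}|v_i|^p\,d_{\Omega_i}^{\alpha-n+t}<\infty$ for all balls $B$ and all $t>0$.
\item[(c)] Let $R\in\W_\infty$, and let $\cD$ be $\cA_{l,M}(R)$ or $\cB_{l,M}(R)$, formed in $\W_\infty$. If $Q_0\in\cD$, then $\ell(R)^{\alpha-n}\int_R|v_i|^p\le\Lambda_{l,M}\,\#\cD$ for all large $i$.
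\end{itemize}
\end{proposition}

\begin{proof}
Let $\W$ be a dyadic Whitney decomposition of $\Omega$, and put $A_i=\sum_{Q\in\W}\ell(Q)^{\alpha-n}\int_Q|u_i|^p$. By assumption there are $\eps_i>0$ with $\eps_i\to0$ and $\int_\Omega e_i\le\eps_iA_i$. Apply Lemma~\ref{lemma:select} to
\[
\nu_i(Q)=A_i^{-1}\ell(Q)^{\alpha-n}\int_Q|u_i|^p,\qquad\sigma_i(Q)=(\eps_iA_i)^{-1}\int_Qe_i,
\]
and call the selected cube $Q^i$. Choose $T_i$ with $T_iQ^i=Q_0$, and $c_i$ with $\int_{Q_0}|v_i|^p=1$. For $R$ in $\W_i=T_i\W$, a change of variables gives
\begin{equation}\label{eq:scale}
\frac{\nu_i(T_i^{-1}R)}{\nu_i(Q^i)}=\ell(R)^{\alpha-n}\int_R|v_i|^p,\qquad
\eps_i\frac{\sigma_i(T_i^{-1}R)}{\nu_i(Q^i)}=\int_R\tilde e_i.
\end{equation}

Since $d_{\Omega_i}\simeq1$ on $Q_0$, a subsequence of $T_i$ produces a weak tangent $F$. Every cube of $\W_i$ has some side length $2^j$ and vertices in $2^{\min\{j,0\}}\Z^n$. There are countably many cubes of this form, so we may assume that each of them either belongs to $\W_i$ for all large $i$, or does so for no large $i$. Let $\W_\infty$ consist of the cubes of the first kind. Only finitely many cubes of the above form meet a given bounded set and have side length in a given compact subinterval of $(0,\infty)$. Therefore the cubes of $\W_i$ which meet a given compact subset of $F^c$ are, for large $i$, exactly those of $\W_\infty$. It follows that $\W_\infty$ is a Whitney decomposition of $F^c$. For the same reason, each fixed family $\cA_{l,M}(R)$ or $\cB_{l,M}(R)$ is the same in $\W_i$ as in $\W_\infty$ when $i$ is large.

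Every $R\in\W_\infty$ belongs to some $\cA_{l,M}(Q_0)$, so (a) follows from \eqref{eq:down} and \eqref{eq:scale}. Likewise (c) follows from \eqref{eq:up}. Finally, the cubes of $\W_i$ meeting a ball $B$ lie in $MQ_0$ for some $M$ independent of $i$. By \eqref{eq:down} and \eqref{eq:scale}, the integral in (b) is at most $C\sum_{l\ge-\log_2M}2^{-lt}\Lambda_{l,M}<\infty$.
\end{proof}

The degree of the limit polynomial enters through the following consequence of (c).

\begin{lemma}\label{lemma:assouad}
In the situation of Proposition~\ref{prop:blow}, let $G$ be the component of $F^c$ containing $Q_0$, and let $P\ne0$ be a polynomial of degree $k$.
\begin{itemize}
\item[(i)] If $v_i\to P$ in $L^p_{\rm loc}(G)$ and $G$ is an unbounded John domain, then $\dima\partial G\ge\alpha_k$.
\item[(ii)] If $v_i\to P$ in $L^p_{\rm loc}(F^c)$ and $\alpha_k\le n$, then $\dima F\ge\alpha_k$.
\end{itemize}
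\end{lemma}

\begin{proof}
(i) By \eqref{eq:chain}, there is $M$ such that for arbitrarily large $l$ some $R\in\W_\infty$ satisfies $R\sub G$, $\ell(R)=2^l$ and $Q_0\in\cD:=\cB_{l,M}(R)$. Letting $i\to\infty$ in (c) and using \eqref{eq:w} and \eqref{eq:wlow}, we get
\[
\#\cD\ge c\,w(R)/\Lambda_{l,M}\ge c\,l^{-2}\,2^{l\alpha_k}.
\]
The members of $\cD$ are unit cubes in $G\cap MR$ with disjoint interiors, and each has a point of $\partial G$ within distance $4\sqrt n$. These points lie in a ball of radius $C2^l$ centered at one of them, and at least $c\,\#\cD$ unit balls are needed to cover them. Hence $\dima\partial G\ge\alpha_k$.

(ii) We may assume that $\dima F<a<n$. Fix $z\in F$. Then $|F_{\tau r}\cap B(z,r)|\le C\tau^{n-a}r^n$ for $0<\tau<1$. So for a fixed small $\tau$, every ball $B(z,r)$ contains a point at distance at least $\tau r$ from $F$. A Whitney cube $R$ containing this point has side $2^l\simeq r$, and for large $r$ we have $Q_0\in\cA_{l,M}(R)$ with $M$ independent of $r$. Now argue as in (i), with $\cD=\cA_{l,M}(R)$ and with $F$ in place of $\partial G$.
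\end{proof}

\section{Sufficiency in Theorems~\ref{thm:main} and~\ref{thm:all}}\label{sect:suff}

\begin{proof}[Proof of sufficiency in Theorem~\ref{thm:all}]
Assume that \eqref{eq:hardy} fails. Then Proposition~\ref{prop:blow} applies with $\alpha=n+\beta-mp$, suitable $u_i$, and $e_i=|\nabla^mu_i|^pd_\Omega^\beta$, extended by zero. Here $\tilde e_i=|\nabla^mv_i|^pd_{\Omega_i}^\beta$. By (a), on each $R\in\W_\infty$ the functions $v_i$ are bounded in $L^p$ and $\nabla^mv_i\to0$ in $L^p$. Thus they are bounded in $W^{m,p}$ on $R$. By the Rellich--Kondrachov theorem, a subsequence converges in $L^p_{\rm loc}(F^c)$ and almost everywhere to a function $v$ with $\nabla^mv=0$.

On the component $G\supset Q_0$ of $F^c$, the function $v$ equals a polynomial $P$ of degree $k<m$. We have $P\ne0$ because $\int_{Q_0}|P|^p=1$. Fatou's lemma and (b) give \eqref{eq:int}. By Lemma~\ref{lemma:assouad}(i), either $G$ is not an unbounded John domain or $\dima\partial G\ge\alpha_k$. So the condition of the theorem fails.
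\end{proof}

\begin{proof}[Proof of sufficiency in Theorem~\ref{thm:main}]
Assume that \eqref{eq:hardy} fails, and let $F$, $G$, $P$ and $k$ be as in the previous proof. We first show that $|G^c|=0$. Since $\beta<p-1$, we have $\alpha_k\le n+\beta-p<n-1$. Taking $t=n-1-\alpha_k$ in \eqref{eq:sum} and using \eqref{eq:wlow}, we see that $\sum\ell(Q)^{n-1}<\infty$, where the sum runs over the Whitney cubes of $G$ meeting any fixed ball $B$. The Lipschitz functions $\psi_\delta=\min\{1,(d_G/\delta-1)_+\}$ on $\R^n$ converge pointwise to $\chi_G$ as $\delta\to0$, and
\[
\int_B|\nabla\psi_\delta|\,dx\le\delta^{-1}\bigl|B\cap\{\delta\le d_G\le2\delta\}\bigr|
\le2\sum_{Q\cap B\ne\emptyset,\ \ell(Q)\le2\delta}\ell(Q)^{n-1}\longrightarrow0.
\]
Hence the distributional gradient of $\chi_G$ vanishes, and $|G^c|=0$.

It follows that $G=F^c$ and $|F|=0$. For $0<t<n-\alpha$ we now have
\[
\int_{B\cap F_\rho}|P|^p\,dx\le\rho^{n-\alpha-t}\int_{B\cap G}|P|^p\,d_G^{\alpha-n+t}\,dx.
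\]
By \eqref{eq:int} and Lemma~\ref{lemma:negl}, $P$ is negligible on $F$. By Lemma~\ref{lemma:assouad}(ii), $\dima F\ge\alpha_k$. So the condition of the theorem fails.
\end{proof}

\section{Isoperimetry and necessity}\label{sect:nec}

Throughout this section $P\ne0$ is a polynomial of degree $k<m$ and $w$ is the weight \eqref{eq:w}. Let $\cC$ be a system of dyadic cubes. For $S\sub\cC$, let $\partial S$ consist of the cubes of $S$ which have a neighbor in $\cC\setminus S$. We say that $(\cC,w)$ is \emph{isoperimetric}, with constant $K\ge1$, if
\[
w(S)\le K\,w(\partial S)\qquad\text{for all finite }S\sub\cC.
\]

\begin{lemma}\label{lemma:iso}
Let $\W$ be a dyadic Whitney decomposition of a domain $G$ which admits an $(m,p,\beta)$-Hardy inequality. Then $(\W,w)$ is isoperimetric, with a constant depending only on $n,m,p,\beta$ and the constant in \eqref{eq:hardy}.
\end{lemma}

\begin{proof}
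Let $\{\varphi_Q\}$ be the usual Whitney partition of unity \cite[Chapter VI]{St}. The support of $\varphi_Q$ meets only the neighbors of $Q$, and $|\nabla^j\varphi_Q|\le C\ell(Q)^{-j}$. For finite $S\sub\W$ put $u=P\sum_{Q\in S}\varphi_Q$. Then $u=P$ on the cubes of $S\setminus\partial S$, and $u=0$ on the cubes with no neighbor in $S$. On all these cubes $\nabla^mu=0$. Any other cube $Q$ is a neighbor of a member of $\partial S$, and there $|\nabla^mu|\le C\ell(Q)^{-m}\|P\|_Q$ by \eqref{eq:poly}. Thus
\[
w(S\setminus\partial S)\le C\int_G|u|^pd_G^{\beta-mp}\,dx\le C\int_G|\nabla^mu|^pd_G^\beta\,dx\le Cw(\partial S).\qedhere
\]
\end{proof}

For $f\colon\cC\to\R$ let $Df(Q)=\max_{Q'\sim Q}|f(Q)-f(Q')|$. The next lemma is the familiar passage from an isoperimetric to a Sobolev inequality (cf.\ \cite{M}), with room for a slowly varying factor.

\begin{lemma}\label{lemma:sob}
Let $(\cC,w)$ be isoperimetric with constant $K$, and let $h\colon\cC\to(0,\infty)$ satisfy $h(Q')\ge(1-\frac1{2K})h(Q)$ whenever $Q\sim Q'$. Then
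\[
\sum_\cC f^\theta hw\le(2K\theta)^\theta\sum_\cC(Df)^\theta hw
\]
for all $\theta\ge1$ and all finitely supported $f\ge0$.
\end{lemma}

\begin{proof}
Let $g=f^\theta h$ and $D^+g(Q)=\max_{Q'\sim Q}(g(Q)-g(Q'))$. For $t>0$, a cube $Q$ belongs to $\partial\{g>t\}$ exactly when $g(Q)-D^+g(Q)\le t<g(Q)$. Hence
\[
\sum gw=\int_0^\infty w(\{g>t\})\,dt\le K\sum(D^+g)\,w.
\]
The assumption on $h$ and the convexity of $x^\theta$ give $D^+g\le\frac1{2K}g+\theta f^{\theta-1}(Df)h$. Absorbing the first term, we get $\sum f^\theta hw\le2K\theta\sum f^{\theta-1}(Df)hw$. The claim follows from H\"older's inequality.
\end{proof}

We now turn the qualitative smallness of $P$ into a uniform estimate with a gain in the exponent. For a ball $B$ of radius $r$, write
\[
\cC(B)=\{Q\in\cC:x_Q\in B,\ \ell(Q)\le r\}.
\]

\begin{lemma}\label{lemma:pack}
Let $Z\neq\emptyset$ be closed, and let $\cC$ be a system of dyadic cubes with $\dist(Q,Z)\le4\diam Q$ for all $Q\in\cC$. Assume that $(\cC,w)$ is isoperimetric, and that either $P$ is negligible on $Z$ or \eqref{eq:sum} holds. Then there are $\eps,C>0$ such that for every ball $B=B(x,r)$,
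\begin{equation}\label{eq:pack}
\sum_{Q\in\cC(B)}\ell(Q)^{-\eps}w(Q)\le Cr^{\alpha-\eps}\|P\|_B^p,
\end{equation}
and for every $0<\rho\le r$,
\begin{equation}\label{eq:count}
\#\{Q\in\cC(B):\ell(Q)=\rho\}\le C(r/\rho)^{\alpha_k-\eps}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $\theta=n+|\alpha|+2$, and choose $0<\eps\le1$ with $4^{-\eps}\ge1-\frac1{2K}$. For every $A>0$, Lemma~\ref{lemma:sob} applies to
\[
h_A(Q)=\min\{\ell(Q)^{-\eps},A\,\ell(Q)^\eps\}.
\]

To a ball $B=B(x,r)$ we associate the function on $\cC$ given by
\[
f_B(Q)=\min\{1,(2-|x_Q-x|/r)_+\}\ \text{ if }\ell(Q)\le r,\qquad f_B(Q)=0\ \text{ otherwise}.
\]
Then $Df_B(Q)\le C\ell(Q)/r$, and $Df_B(Q)=0$ unless $\ell(Q)\le4r$ and $Q\sub CB$. There are at most $C(r/\rho)^n$ such cubes of side $\rho$, and each has $\|P\|_Q\le C\|P\|_B$. Since $\theta-n+\alpha\pm\eps\ge1$, summing a geometric series gives
\begin{equation}\label{eq:cost}
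\sum_{Q\in\cC}Df_B(Q)^\theta\,\ell(Q)^{\pm\eps}\,w(Q)\le Cr^{\alpha\pm\eps}\|P\|_B^p.
\end{equation}

Fix $B$ and $A$. We claim that, as $\delta\to0$,
\begin{equation}\label{eq:claim}
\sum_{Q\in\cC(B),\ \ell(Q)>\delta}h_A(Q)w(Q)\le Cr^{\alpha-\eps}\|P\|_B^p+o(1),
\end{equation}
with $C$ independent of $A$ and $B$. Letting $\delta\to0$ and then $A\to\infty$ will prove \eqref{eq:pack}.

Suppose first that \eqref{eq:sum} holds. The function $f=f_B\chi_{\{\ell>\delta\}}$ has finite support, and
\[
Df\le Df_B+\chi_{\{Q:\ \ell(Q)\le4\delta,\ Q\sub CB\}}.
\]
By Lemma~\ref{lemma:sob} and \eqref{eq:cost}, estimate \eqref{eq:claim} holds with the error term $CA\sum\ell(Q)^\eps w(Q)$, summed over $Q\sub CB$ with $\ell(Q)\le4\delta$. This is the tail of a convergent series.

Suppose then that $P$ is negligible on $Z$. Divide the compact set $Z'=Z\cap\overline{3B}$ into the sets $Z_j$, $0\le j\le k$, on which $P$ vanishes to order exactly $j$. Each $Z_j$ is empty or has zero $(\alpha_j+\eps)$-dimensional Hausdorff measure. Moreover, $\|P\|_{B(z,\rho)}\le C(P,B)\rho^j$ for $z\in Z_j$ and $\rho\le1$. Covering each $Z_j$ by balls centered in it and passing to a finite subcover of $Z'$, we find balls $B_i$ of radii $r_i\le\delta$ with
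\[
Z'\sub\bigcup_iB_i,\qquad\sum_ir_i^{\alpha+\eps}\|P\|_{B_i}^p\le\delta.
\]
Put $f=(f_B-\max_if_{B_i})_+$, where an empty maximum is zero. If $f_B(Q)>0$ and $\ell(Q)$ is small enough, then $x_Q$ is within $5\diam Q$ of $Z'$. Consequently $Q\in\cC(B_i)$ for some $i$, and $f(Q)=0$. So $f$ has finite support. It equals $1$ on the cubes in \eqref{eq:claim}, and
\[
(Df)^\theta\le2^\theta\Bigl((Df_B)^\theta+\sum_i(Df_{B_i})^\theta\Bigr).
\]
Apply Lemma~\ref{lemma:sob}, and use \eqref{eq:cost} with the minus sign for $B$ and the plus sign for the $B_i$. This gives \eqref{eq:claim} with the error term $CA\delta$.

Finally, by \eqref{eq:poly} a cube $Q\in\cC(B)$ of side $\rho$ has $w(Q)\ge c\rho^\alpha(\rho/r)^{kp}\|P\|_B^p$. Inserting this in \eqref{eq:pack} yields \eqref{eq:count}.
\end{proof}

\begin{proposition}\label{prop:nec}
Let $\W$ be a dyadic Whitney decomposition of a domain $G\ne\R^n$. Assume that $(\W,w)$ is isoperimetric, and that either $P$ is negligible on $\partial G$ or \eqref{eq:int} holds. Then $G$ is an unbounded John domain and $\dima\partial G<\alpha_k$.
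\end{proposition}

\begin{proof}
Lemma~\ref{lemma:pack} applies with $\cC=\W$ and $Z=\partial G$. Fix $Q\in\W$ and let $S_N=\{Q'\in\W:\kappa(Q,Q')\le N\}$. Since $\partial S_N\sub S_N\setminus S_{N-1}$, the isoperimetric inequality gives
\[
w(S_N)\ge(1+1/K)^Nw(Q).
\]
Suppose that no cube of $S_N$ is larger than $Q$. Then the centers of these cubes lie in $B(x_Q,CN\ell(Q))$, which is covered by $CN^n$ balls $B$ of radius $\ell(Q)$. For each of these balls, \eqref{eq:pack} and \eqref{eq:poly} give $w(\W(B))\le C\ell(Q)^\alpha\|P\|_B^p\le CN^{kp}w(Q)$. Hence
\[
(1+1/K)^N\le CN^{n+kp}.
\]
This is false for some $N$ independent of $Q$. By Lemma~\ref{lemma:john}, $G$ is an unbounded John domain.

Now let $z\in\partial G$ and $0<\rho<r$. For $y\in\partial G\cap B(z,r)$, apply \eqref{eq:chain} to a Whitney cube very close to $y$. This gives a cube $R\in\W$ with $\rho\le\ell(R)<4\rho$ and $|y-x_R|\le C\rho$. All such cubes belong to $\W(B(z,Cr))$, so by \eqref{eq:count} there are at most $C(r/\rho)^{\alpha_k-\eps}$ of them. Thus $\dima\partial G\le\alpha_k-\eps$.
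\end{proof}

\begin{proof}[Proof of necessity in Theorems~\ref{thm:main} and~\ref{thm:all}]
Assume that \eqref{eq:hardy} holds. By Lemmas~\ref{lemma:inherit} and~\ref{lemma:iso}, $(\W,w)$ is isoperimetric whenever $\W$ is a dyadic Whitney decomposition of a limit domain and $\deg P<m$. Proposition~\ref{prop:nec} then gives the condition of Theorem~\ref{thm:all}.

Let $\beta<p-1$, and let $P$, of degree $k<m$, be negligible on a weak tangent $F$. Since $\nabla^kP$ vanishes nowhere, $\dimh F\le\alpha_k<n-1$. Such a set has empty interior and does not separate $\R^n$. Hence $G=F^c$ is a limit domain with $\partial G=F$, and Proposition~\ref{prop:nec} gives $\dima F<\alpha_k$.
\end{proof}

We record the higher order counterpart of the self-improvement theorem of \cite{KZ}.

\begin{coro}\label{coro:open}
For fixed $m$ and $\Omega$, the pairs $(p,\beta)$ for which \eqref{eq:hardy} holds form a relatively open subset of $[1,\infty)\times\R$.
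\end{coro}

\begin{proof}
If \eqref{eq:hardy} holds for $(p,\beta)$, then the isoperimetric constant $K$ in the previous proof is the same for all limit domains and all $P$. Let $w'$ be the weight of $P$ for parameters $(p',\beta')$, and put $h=w'/w$. By \eqref{eq:poly}, $h(Q')/h(Q)\to1$ as $(p',\beta')\to(p,\beta)$, uniformly over all neighbors $Q\sim Q'$ and all $P$. For $(p',\beta')$ near $(p,\beta)$, Lemma~\ref{lemma:sob} with $\theta=1$ and $f=\chi_S$ therefore gives $w'(S)\le2K\sum(D\chi_S)w'\le Cw'(\partial S)$. By Proposition~\ref{prop:nec}, the condition of Theorem~\ref{thm:all} holds for $(p',\beta')$.
\end{proof}

\section{Inequalities of fractional order}\label{sect:frac}

In this section $m-1<s<m$, $\alpha=n-sp$, $1<p<\infty$ and $1\le q\le\infty$. Let $u=\sum_{j\in\Z}\Delta_ju$ be the standard homogeneous Littlewood--Paley decomposition. Then $\|u\|_{\dot F^s_{p,q}}$ is the $L^p(\ell^q)$-norm of $(2^{js}\Delta_ju)_j$; see \cite[Chapter 5]{T}. We need two elementary estimates for $u\in C_0^\infty(\R^n)$.

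First, $\|\Delta_ju\|_p\le C\min\{\|u\|_p,2^{-jm}\|\nabla^mu\|_p\}$. Hence, for every $\lambda>0$,
\begin{equation}\label{eq:interp}
\|u\|_{\dot F^s_{p,q}}\le\sum_j2^{js}\|\Delta_ju\|_p\le C\lambda^{-s}\|u\|_p+C\lambda^{m-s}\|\nabla^mu\|_p.
\end{equation}

Second, let $u^*=\sup_j2^{js}|\Delta_ju|$, and let $\cM$ be the Hardy--Littlewood maximal operator. Then $\|u^*\|_p\le\|u\|_{\dot F^s_{p,q}}$ and $|\nabla^m\Delta_ju|\le C2^{j(m-s)}\cM u^*$. Given a cube $R$, write $u=u'+u''$, where $u'$ collects the terms with $2^j\ell(R)\le1$. We get $|\nabla^mu'|\le C\ell(R)^{s-m}\cM u^*$ and $|u''|\le C\ell(R)^su^*$. The classical Poincar\'e inequality for $u'$ now yields
\begin{equation}\label{eq:poinc}
\inf_{\deg\pi<m}\|u-\pi\|_{L^a(R)}\le C\ell(R)^s\|\cM u^*\|_{L^a(R)},\qquad a\in\{1,p\}.
\end{equation}

\begin{proof}[Proof of sufficiency in Theorem~\ref{thm:frac}]
Assume that \eqref{eq:frac} fails. By the maximal theorem, Proposition~\ref{prop:blow} applies with suitable $u_i$ and $e_i=(\cM\cM u_i^*)^p$. Since $r_i\in2^\Z$, we have $\tilde e_i=(\cM\cM v_i^*)^p$. For any cube $R\supset Q_0$, property (a) gives
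\[
\|\cM v_i^*\|_{L^1(R)}\le C|R|\inf_{Q_0}\cM\cM v_i^*\longrightarrow0.
\]
By \eqref{eq:poinc}, the distance in $L^1(R)$ from $v_i$ to the polynomials of degree less than $m$ tends to zero. As $v_i$ is bounded in $L^1(Q_0)$, a subsequence converges in $L^1_{\rm loc}(\R^n)$ and almost everywhere to a polynomial $P$ of degree $k<m$. For $R\in\W_\infty$, property (a) and \eqref{eq:poinc} with $a=p$ give polynomials $\pi_i$ of degree less than $m$ with $\|v_i-\pi_i\|_{L^p(R)}\to0$. Necessarily $\pi_i\to P$. So $v_i\to P$ in $L^p_{\rm loc}(F^c)$, and $P\ne0$.

Since $k<s$, we have $\alpha_k<n$, and Lemma~\ref{lemma:assouad}(ii) gives $\dima F\ge\alpha_k$. For large $i$ we have $d_{\Omega_i}<2\rho$ on $B\cap F_\rho$, and $v_i$ vanishes outside $\Omega_i$. Thus, for $0<t<sp$, Fatou's lemma and (b) give
\[
\int_{B\cap F_\rho}|P|^p\,dx\le(2\rho)^{n-\alpha-t}\sup_i\int_{B\cap\Omega_i}|v_i|^pd_{\Omega_i}^{\alpha-n+t}\,dx\le C\rho^{n-\alpha-t}.
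\]
By Lemma~\ref{lemma:negl}, $P$ is negligible on $F$. So the condition of the theorem fails.
\end{proof}

\begin{proof}[Proof of necessity in Theorem~\ref{thm:frac}]
Assume \eqref{eq:frac}, and let $P$, of degree $k<s$, be negligible on a weak tangent $F$. Then $F\neq\R^n$, and \eqref{eq:frac} holds in $F^c$ by Lemma~\ref{lemma:inherit}. Since the norm is non-local, we replace the Whitney decomposition by the system $\cT$ of all dyadic cubes meeting $F$. It is enough to show that $(\cT,w)$ is isoperimetric, for then \eqref{eq:count} gives $\dima F\le\alpha_k-\eps$.

Let $R\in\cT$, $L\in\N$ and $\delta=2^{-L}\ell(R)$, and put $\cT_L(R)=\{Q\in\cT:\ell(Q)=\delta,\ Q\sub4R\}$. Take $\eta\in C_0^\infty(2R)$ with $\eta=1$ on $R$ and $|\nabla^j\eta|\le C\ell(R)^{-j}$. Take also a smooth $\zeta$ supported in $F_\delta$, with $\zeta=1$ on $F_{\delta/4}$ and $|\nabla^j\zeta|\le C\delta^{-j}$. Then $u=P\eta-P\eta\zeta$ belongs to $C_0^\infty(F^c)$. The support of $\eta\zeta$ is covered by the cubes $3Q$ with $Q\in\cT_L(R)$. Apply \eqref{eq:interp} to $P\eta$ with $\lambda=\ell(R)$ and to $P\eta\zeta$ with $\lambda=\delta$. By \eqref{eq:poly} this gives
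\[
\|u\|_{\dot F^s_{p,q}}^p\le Cw(R)+Cw(\cT_L(R)).
\]
A cube of $\cT$ containing $x$ has diameter at least $\dist(x,F)$, and $u=P$ on $R\setminus F_\delta$. Therefore
\begin{equation}\label{eq:test}
\begin{split}
\sum_{Q\in\cT,\ Q\sub R,\ \ell(Q)\ge\delta}w(Q)
&\le C\int_R|P|^p\max\{\dist(x,F),\delta\}^{-sp}\,dx\\
&\le C\int_{F^c}|u|^pd_{F^c}^{-sp}\,dx+C\delta^{-sp}\int_{R\cap F_\delta}|P|^p\,dx\\
&\le Cw(R)+Cw(\cT_L(R)),
\end{split}
\end{equation}
with $C$ independent of $R$ and $L$.

Dyadic ancestors of cubes in $\cT$ belong to $\cT$. If $Q\in\cT_L(R)$, then the ancestors of $Q$ and $R$ of side $2\ell(R)$ intersect, so $\kappa(Q,R)\le L+3$. Given a finite $S\sub\cT$, let $S'$ consist of the cubes whose graph ball of radius $2L+3$ lies in $S$. Sum \eqref{eq:test} over all $R$ which are ancestors of generation $0,\dots,L$ of some cube in $S'$. Each cube of $S'$ then appears $L+1$ times on the left. Only cubes of $S$ appear on the right, each at most $C(n)$ times. Hence $(L+1)w(S')\le Cw(S)$.

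Fix $L$ so large that this gives $w(S')\le w(S)/2$. Every cube of $S\setminus S'$ is within graph distance $2L+3$ of $\partial S$. Thus $w(S)\le2w(S\setminus S')\le C(L)w(\partial S)$, as required.
\end{proof}

\section{Examples and sharpness}\label{sect:ex}

We finish with examples in which the criteria can be evaluated completely.

\begin{proof}[Proof of Corollary~\ref{coro:alg}]
Let $E=S\times\Z^{n-b}$. Along a subsequence, the factors $r_i$ defining a weak tangent tend to $0$, to $\infty$ or to a positive number. Accordingly, the tangent is a point, an affine $(n-b)$-plane, or a translated and dilated copy of $E$. A pair $(F,P)$ violating the condition of Theorem~\ref{thm:main} satisfies $\dimh F\le\alpha_{\deg P}\le\dima F$. By assumption no $\alpha_j$ equals $0$ or $n-b$, so only $F=E$ needs to be considered.

The set $E$ is countable and $\dima E=n-b$. Thus $P$ is negligible on $E$ exactly when $\nabla^jP=0$ on $E$ for all $j<m-n/p$. Also, $\alpha_{\deg P}\le\dima E$ means that $\deg P\le m-b/p$. A polynomial on $\R^b$ as in the corollary has both properties when regarded as a polynomial on $\R^n$. Conversely, a non-zero polynomial on $\R^n$ with these properties is non-zero on some slice $\R^b\times\{z\}$, $z\in\Z^{n-b}$, and its restriction to that slice is as in the corollary.
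\end{proof}

\begin{example}
Let $n=3$ and $p=2$, and consider the corrugated lattices
\[
E_\eps=\{(i,j,(-1)^{i+j}\eps):i,j\in\Z\},\qquad\eps\ge0.
\]
Their weak tangents are points, planes and copies of $E_\eps$, and $\dimh E_\eps=0<1<2=\dima E_\eps$. The set $E_\eps$ lies in a plane only for $\eps=0$. By Corollary~\ref{coro:rellich}, Rellich's inequality fails in $\R^3\setminus E_0$ and holds in $\R^3\setminus E_\eps$ for every $\eps>0$.

However, $E_\eps$ is the image of $E_0$ under the diffeomorphism
\[
(x,y,z)\mapsto(x,y,z+\eps\cos\pi x\cos\pi y),
\]
which for small $\eps$ is as close to the identity as we wish in any given $C^N$-norm. So Rellich's inequality is not preserved by smooth bi-Lipschitz maps. By Theorem~\ref{thm:main}, none of these domains admits a $(1,2,0)$-Hardy inequality. Hence Rellich's inequality in $\R^3\setminus E_\eps$ cannot be reached by iterating first order Hardy inequalities.
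\end{example}

\begin{example}\label{ex:smooth}
Let $\Omega$ be a bounded $C^1$ domain, and let $j\ge0$ be the least integer with $\alpha_j\ge n-1$. The limit domains are half-spaces and copies of $\Omega$. In each of them, a ball centered on the boundary contains about $\rho^{1-n}$ Whitney cubes of side comparable to $\rho$ when $\rho$ is small. By \eqref{eq:poly} and \eqref{eq:sum}, condition \eqref{eq:int} therefore holds exactly when $\nabla^iP=0$ on $\partial G$ for all $i<j$.

Half-spaces are unbounded John domains, whereas $\Omega$ is not. So by Theorem~\ref{thm:all}, inequality \eqref{eq:hardy} fails if and only if either
\[
\beta\in\{p-1,2p-1,\dots,mp-1\},
\]
or some non-zero polynomial of degree less than $m$ vanishes to order at least $j$ on $\partial\Omega$.

For $m=3$ and $2p-1<\beta<3p-1$ we have $j=1$. A non-zero polynomial of degree at most two which vanishes on $\partial\Omega$ has a non-zero extremum inside $\Omega$. Its quadratic part is definite, since every line through the extremal point meets $\partial\Omega$. Consequently, for these parameters a bounded $C^1$ domain admits the inequality if and only if it is not an ellipsoid.
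\end{example}

Finally, Theorem~\ref{thm:main} does not extend to $\beta=p-1$ for any $m$. If $\Omega$ is a ball, then every weak tangent of $\Omega^c$ has Hausdorff dimension $n$, while $\alpha_{m-1}=n-1$. So there are no negligible polynomials of degree less than $m$, and the condition of the theorem is satisfied. Nevertheless, \eqref{eq:hardy} fails by Example~\ref{ex:smooth}.

\end{document}
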